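\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tsp}{\mathrm{tsp}}
\newcommand{\mst}{\mathrm{mst}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\smparagraph}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\boxed@}{}
\newcommand{\tbox}[1]{\medskip\noindent\fbox{\parbox{0.97\textwidth}{#1}}\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}[lemma]{Definition}

\title{Stochastic TSP via Matching Containers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{stochastic traveling salesperson problem}, an $n$-point metric is known in advance and each point becomes active independently with probability at least $p$. A sparse graph $H$ has to be fixed before the active set is drawn. The active points must then be toured using only edges of $H$ between active points.

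Goemans and Vondr\'ak [SODA'04] showed that $O(n\log n/p)$ edges capture the minimum spanning tree of the active points, which gives a $2$-approximate tour. In the same line of work, matching and vertex cover now have $(1\pm\epsilon)$-approximate sparsifiers of optimal size. For TSP, to our knowledge, no ratio below $2$ was known with $o(n^2)$ edges.

We prove that every metric has a graph $H$ with $n(\log n)^{O(1/\epsilon)}/p$ edges that contains a $(1+\epsilon)$-approximate tour with high probability. For fixed $\epsilon$ the size is optimal up to a polylogarithmic factor. The statement fails without independence, and it fails without the triangle inequality.

The recent analyses of stochastic matching build a solution with limited correlation out of alternating paths, which TSP does not offer. We instead place near-optimal solutions in a short list of sparse \emph{containers}, and show that inside dense regions of the metric one container serves almost every active set. The result is existential: we do not construct $H$ in polynomial time.
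\end{abstract}

\tableofcontents

\section{Introduction}

This paper asks how many edges of a metric must be kept in order to tour a random subset of its points almost optimally. The question belongs to the study of sparsification under random failures, which began with spanning trees \cite{GV06} and whose best understood case is stochastic matching.

\smparagraph{Problem Definition:} Let $(V,d)$ be a metric on $n\ge 3$ points. A random set $X\subseteq V$ of \emph{active} points contains each $v$ independently with a known probability $p_v\ge p>0$. Let $\tsp(Y)$ be the length of a shortest tour of a set $Y$. For a graph $H$ on $V$, let $\tsp_H(X)$ be the length of a shortest closed walk in the induced subgraph $H[X]$ that visits all of $X$. We want a sparse $H$, chosen without knowing $X$, for which the ratio
$$\tsp_H(X)/\tsp(X)$$
is close to $1$ with high probability. The complete graph has ratio $1$. At the other end, $\Omega(n/p)$ edges are needed just to keep $H[X]$ connected.

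\smparagraph{Motivation:} A delivery service has a fixed list of addresses, and a different subset needs a visit each day. In \emph{a priori} optimization \cite{Jai88} the service commits to one master tour and pays for this with longer routes. Here it commits only to a set of candidate edges and optimizes over them daily. We would like to know whether this weaker commitment can be nearly free.

\smparagraph{Prior Work:} Goemans and Vondr\'ak \cite{GV06} proved that $O(n\log n/p)$ edges contain the minimum spanning tree of $X$ with high probability. Doubling the tree gives ratio $2$ for TSP. Vondr\'ak \cite{Von07} then treated TSP and other shortest-path problems in general graphs, by preserving all distances up to a factor $c\ge3$. See Table~\ref{tab}.

For matching, a long sequence of papers starting with \cite{Blum15} reached ratio $1-\epsilon$ in \cite{BDH20}. Azarmehr, Behnezhad, Ghafari and Rubinfeld \cite{ABGR25} reduced the degree to $(1/p)^{O_\epsilon(1)}$ using local computation algorithms. The optimal $O_\epsilon(1/p)$ was obtained recently by Behnezhad \cite{Beh26} and, with weights, by Derakhshan, Ghasemi and Yu \cite{DGY26}. Independent vertex arrivals \cite{ACR26} and vertex cover \cite{vdB26} also have near-optimal sparsifiers. TSP is named in \cite{ABGR25} as another member of this family of problems, but we know of no improvement on the factor $2$ for it with $o(n^2)$ edges. This leaves the following question.

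\begin{center}
\emph{Does a near-linear number of edges always suffice for a $(1+\epsilon)$-approximate tour?}
\end{center}

We show that it does.

\tbox{\textbf{Result 1} (formalized as Theorem~\ref{thm:main}). For every $\epsilon\in(0,1)$, every $n$-point metric has a graph $H$ with $n(\log n)^{O(1/\epsilon)}/p$ edges such that, with probability at least $1-1/n$,
$$\tsp_H(X)\le(1+\epsilon)\cdot\tsp(X).$$}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|l|}
\hline
\textbf{Reference}&\textbf{Approximation}&\textbf{Edges}&\textbf{Input}\\\hline
\cite{GV06}&$2$&$O(n\log n/p)$&Any metric\\\hline
\cite{Von07}&$c\ge 3$&$O(p^{-2c}n^{1+2/c}\log^2 n)$&Any weighted graph\\\hline\hline
\textbf{This Work}&$1+\epsilon$&$n(\log n)^{O(1/\epsilon)}/p$&Any metric\\\hline
\end{tabular}
\caption{Sparsifiers for TSP on a random subset of the vertices.}\label{tab}
\end{table}

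Nothing is assumed about the dimension or the aspect ratio of the metric. Both remaining hypotheses are needed (Appendix~\ref{app}). If activations may be correlated, beating $4/3$ takes $\Omega(n^2)$ edges. In weighted graphs without the triangle inequality, beating $2$ takes $n^2/\mathrm{polylog}\,n$ edges.

Result 1 has two limitations. It is an existence theorem, and our construction takes exponential time. It also concerns random points and not random edges, so it does not improve the matching bounds above.

\section{Our Techniques}

\subsection{Key Tool: Containers in Place of Limited Correlation}

The analyses in \cite{BDH20,ABGR25,Beh26,DGY26} replace the optimal matching by another one whose vertices are only weakly correlated. They rely on the fact that two matchings differ by alternating paths, which can be switched separately. Tours have no such decomposition, so we take another route.

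\smparagraph{Containers:} No single sparse subgraph holds a good matching for every vertex subset. Ruzsa--Szemer\'edi graphs \cite{AMS12} rule this out. However, a short \emph{list} of sparse subgraphs does. We show that $m^{2s}$ subgraphs with $O(m^2/s)$ edges each contain an optimal perfect matching of every induced subgraph of an $m$-vertex graph that has one (Lemma~\ref{lem:cont}).

The proof is a fingerprint argument in the tradition of Kleitman and Winston \cite{KW82}. The closest statement we know is Lemma 3.1 of \cite{Sub26}, which follows work of Ajaykrishnan E S et al. It lists subexponentially many sparse subgraphs, one of which contains an optimal tour of a given graph. That statement suggested ours, and we do not claim the method as new. What we need is a single list for all vertex subsets.

\smparagraph{From a List to One Graph:} Some container serves at least an $m^{-2s}$ fraction of the active sets. If $s$ is small, concentration of measure puts almost every active set $X$ close to a served set $X'$. We then try to repair the solution for $X'$ into one for $X$. Concentration also plays a central role for vertex cover in \cite{vdB26}.

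\subsection{Overview of Our Approximation Analysis}

Suppose first that all distances are comparable. Cut the tour into short paths and number the edges along each path. Edges with the same number form a bipartite matching. Replacing it by any other perfect matching of the same endpoints creates no cycle, so the containers apply.

The real difficulty is that a general metric has many scales. The choice of container for the short edges may depend on a few remote points, each of which is very expensive to repair. We handle this in three steps.

\begin{enumerate}
\item We process the scales from small to large. Where balls have cheap tours, few points matter at the current scale and we keep all edges between nearby ones. Balls with expensive tours are cut out, together with a surrounding \emph{zone}. This division into sparse and dense parts is borrowed from Bartal, Gottlieb and Krauthgamer \cite{BGK16}, who use it in doubling metrics.
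\item Without a doubling assumption, the tour may cross the boundary of a zone many times. We choose its radius by region growing \cite{GVY96,Bar96}, applied to the logarithm of the radius. The crossings are charged to the part of the tour that is cut out, so the losses of all scales add up to $\epsilon\cdot\tsp(X)$.
\item Every point of a zone is close to a dense ball, which is almost surely occupied. Hence no single point has much influence there. We show that a slightly perturbed optimal tour survives the removal of points at small cost. One container then serves the whole zone (Lemma~\ref{lem:zone}).
\end{enumerate}

\section{Containers and Concentration}

The two lemmas of this section do not refer to TSP.

\begin{lemma}\label{lem:cont}
Let $G$ be a graph on $m$ vertices with real edge costs, and let $1\le s\le m/2$ be an integer. There is a family of at most $m^{2s}$ edge sets, each of size at most $3m^2/s$, with the following property. Whenever $G[U]$ has a perfect matching, some member of the family contains a minimum-cost perfect matching of $G[U]$.
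\end{lemma}
\begin{proof}
Perturb the costs so that distinct edge sets have distinct costs and all strict inequalities between edge sets are kept. Call a matching \emph{canonical} if it is the cheapest perfect matching of its own vertex set. A canonical matching is determined by its vertex set, and its subsets are canonical.

Let $\nu(F)$ count the canonical matchings with exactly $s$ edges that contain $F$, and put $K=(em/2s)^2$. For each canonical $F$ with $|F|\le s$ define
$$Q(F)=F\cup\{f\notin F:\ \nu(F+f)>\nu(F)/K\}.$$
There are at most $m^{2s}$ such sets $F$. Since $\sum_{f\notin F}\nu(F+f)\le s\,\nu(F)$, we have $|Q(F)|\le s+sK\le 3m^2/s$.

Let $M$ be canonical. If $|M|\le s$, then $M\subseteq Q(M)$. Otherwise start from $F=\emptyset$ and, while $|F|<s$ and $M\not\subseteq Q(F)$, add to $F$ an edge of $M\setminus Q(F)$. Each addition divides $\nu(F)$ by at least $K$. Reaching $|F|=s$ would give $1=\nu(F)\le\binom{m}{2s}/K^s<1$. So the process ends with $M\subseteq Q(F)$.
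\end{proof}

The next lemma is a standard blowing-up inequality, stated in a form that suits small $p_v$.

\begin{lemma}\label{lem:conc}
Let $\omega_v\in[0,b]$ satisfy $\sum_v p_v\omega_v\le\Omega$, let $\mA$ be a nonempty family of subsets of $V$, and put $f(X)=\min_{X'\in\mA}\sum_{v\in X\triangle X'}\omega_v$. For $0<\delta\le1$,
$$\Pr[X\in\mA]\cdot\Pr[f(X)\ge4\delta\Omega]\le\exp(-2\delta^2\Omega/b).$$
\end{lemma}
\begin{proof}
Expose the points one at a time. The martingale difference of $f$ at $v$ has absolute value at most $b$ and conditional variance at most $b\,p_v\omega_v$. Take $\lambda=\delta/b$. Since $e^x\le1+x+x^2$ for $|x|\le1$, we get $\E e^{\pm\lambda(f-\E f)}\le e^{\delta^2\Omega/b}$. Markov's inequality gives
$$\Pr[f=0]\le e^{-\lambda\E f+\delta^2\Omega/b},\qquad \Pr[f\ge4\delta\Omega]\le e^{\lambda\E f-3\delta^2\Omega/b}.$$
Multiply the two bounds.
\end{proof}

\section{Preliminaries}

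We write $B(v,r)$ for a closed ball, $\mst(Y)$ for the length of a minimum spanning tree, and $\pi(A)=\sum_{v\in A}p_v$ for the \emph{mass} of $A$. Set
$$\eta=\epsilon/200,\qquad W=(\ln n)^{1/\eta},\qquad L=20\ln n .$$
We assume that $n$ exceeds an absolute constant, that $W\le n$, and that $\pi(V)\ge4L$. In all other cases the complete graph is small enough. We freely use $W\ge(\ln n)^{100}/\epsilon$. Constants in $O(\cdot)$ are absolute.

Recall that $\tsp$ is monotone, and that a connected multigraph with even degrees is a closed walk. If a vertex set $O$ meets every tree of a forest in an even number of vertices, then some subset of the forest's edges has odd degree exactly on $O$. We call this subset a \emph{parity correction}. We also use Chernoff's bound in the following form. A sum of independent $[0,b]$-valued variables with mean $\mu$ satisfies each of
\begin{equation}\label{eq:ch}
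\text{sum}\le2\mu+Lb,\qquad\text{sum}\ge\mu/2-Lb
\end{equation}
except with probability $e^{-L}=n^{-20}$.

\begin{definition}
For $A\subseteq V$, let $\tau(A)$ be the least $x$ with $\Pr[\tsp(X\cap A)\le x]\ge n^{-5}$. Put $\tau=\tau(V)$. A \emph{team} is an inclusion-minimal set of mass at least $L$.
\end{definition}

The function $\tau(\cdot)$ is monotone, and $\Pr[\tsp(X\cap A)<\tau(A)]<n^{-5}$. Also $\tau>0$, by \eqref{eq:ch}. A team has mass at most $L+1$ and at most $L/p+1$ points. Except with probability $2n^{-20}$, it has between $1$ and $4L$ active points. In the same way,
\begin{equation}\label{eq:small}
\pi(A)\le L+1\quad\Longrightarrow\quad\tau(A)\le4L\cdot\mathrm{diam}(A).
\end{equation}

We need nets that survive random deletions, and we get them from a variant of the farthest-point order \cite{Gon85}. Let $w(v,A)$ be the least $r$ with $\pi(A\cap B(v,r))\ge L$, or $\infty$ if there is none.

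\begin{definition}\label{def:net}
Given $U\subseteq V$, order it as follows. If $A$ is the set of points chosen so far, the next point is a $v\in U\setminus A$ that maximizes $w(v,A)$, and $w_v$ denotes this maximum. The \emph{$r$-net} of $U$ is $S(U,r)=\{v\in U:w_v>r\}$.
\end{definition}

The values $w_v$ are nonincreasing along the order, so $S(U,r)$ is a prefix. The predecessors of a net point that lie within distance $r$ of it have mass less than $L$. Every $v\in U\setminus S(U,r)$ has a team of net points within distance $r$. We fix one such team, call its members the \emph{anchors} of $v$, and call the edges from $v$ to them \emph{anchor edges}. A net point is its own anchor. Finally, except with probability $n^{-19}$,
\begin{equation}\label{eq:pred}
\text{every $v\in U$ with $w_v<\infty$ has an active predecessor within distance $w_v$.}
\end{equation}

\begin{lemma}\label{lem:net}
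For $A\subseteq U\subseteq V$ and $r,b>0$:
\begin{enumerate}
\item[(a)] $\pi(S(U,r)\cap A)\le10L(1+\tau(A)/r)$;
\item[(b)] $\sum_{v\in U}p_v\min(w_v,b)\le L^2(b+\tau(U))$;
\item[(c)] if $\mathrm{diam}(U)\le b$, then $\mst(X\cap U)\le3L^2(b+\tau(U))$ except with probability $n^{-18}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $S=S(U,r)\cap A$. By \eqref{eq:ch}, with probability more than $1-n^{-5}$, every point of $S$ has at most $3L$ active predecessors within distance $r$, and $|X\cap S|\ge\pi(S)/2-L$. So some outcome $X$ has these properties and also $\tsp(X\cap A)\le\tau(A)$. Greedy coloring splits $X\cap S$ into at most $3L+1$ classes, in each of which all distances exceed $r$. A class has at most $1+\tau(A)/r$ points. The bound follows.

(b) The sum equals $\int_0^b\pi(S(U,r))\,dr$. Bound the integrand by $n$ for $r<b/n$ and by (a) otherwise. This gives at most $b+10Lb+10L\tau(U)\ln n$.

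(c) By \eqref{eq:pred}, every active point but the first is within $\min(w_v,b)$ of an earlier active point. Apply (b) and \eqref{eq:ch}.
\end{proof}

\section{Stochastic TSP via Containers}

\subsection{Algorithm and Definitions}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds. For every $\epsilon\in(0,1)$, every metric on $n\ge3$ points and all probabilities $p_v\ge p$, some graph $H$ with at most $n(\ln n)^{C/\epsilon}/p$ edges satisfies
$$\Pr\big[\tsp_H(X)\le(1+\epsilon)\,\tsp(X)\big]\ge1-1/n .$$
\end{theorem}

Define the scales $\ell_j=W^j\cdot\tau/(10nW)$, and let $J$ be the least $j\ge0$ with $\ell_j>\tau/W^{24}$. Then $J\le\ln n$. The final graph is the union of $\lceil3\log_2n\rceil$ independent runs of Algorithm 1, which builds sets $V_0\supseteq\dots\supseteq V_J$.

\tbox{\textbf{Algorithm 1:} One run of the construction.
\begin{enumerate}
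\item Let $V_0=S(V,10\ell_0)$. Add the anchor edges of this net and all pairs of $V_0$ at distance at most $3\ell_0$.
\item For each \emph{stage} $j=0,\dots,J-1$, with $\ell=\ell_j$ and $R=W^4\ell$:
\begin{enumerate}
\item For $v\in V_j$ put $B_v=V_j\cap B(v,5W\ell)$, and call $v$ \emph{heavy} if $\tau(B_v)>W^5\ell$. The set $\mH$ of \emph{hubs} is a maximal set of heavy points with pairwise distances above $20W\ell$. For each hub $h$ fix a team $P_h\subseteq B_h$.
\item Draw a radius $\rho\in[20W\ell,20W^2\ell]$ with density proportional to $\rho^{-1-\eta}$. The \emph{zone} is $Z=\{v\in V_j:d(v,\mH)\le\rho\}$. Let $V_{j+1}=(V_j\setminus Z)\cup\bigcup_hP_h$.
\item Join each $v\in Z$ to all of $P_{h(v)}$, where $h(v)$ is its nearest hub. Let $F$ be a maximal forest on $\mH$ whose edges have length at most $3R$. For each $hh'\in F$, join all of $P_h$ to all of $P_{h'}$.
\item Add the edge set $Q_j$ of Lemma~\ref{lem:zone}.
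\end{enumerate}
\item For $j=1,\dots,J$, add the anchor edges of $S(V_j,\ell_j/W^2)$ and all pairs of this net at distance at most $5\ell_j$.
\item Add the anchor edges of $S(V_J,\ell_J/W)$ and all pairs of this net.
\end{enumerate}}

The teams $P_h$ exist, since \eqref{eq:small} shows that a heavy ball has mass above $L+1$. All choices other than the radii are made by fixed rules. A stage without hubs has $Z=\emptyset$ and $V_{j+1}=V_j$, and every claim about it below is trivial.

The next two definitions refer to a fixed stage $j$.

\begin{definition}
A \emph{cover} of $X$ is a family $\mP$ of nonempty sequences of points of $X\cap Z$, repetitions allowed, such that every point of $X\cap Z$ occurs and consecutive entries are at distance at most $2R$. Its \emph{cost} is
$$c(\mP)=d(\mP)+4\rho|\mP|,$$
where $d(\mP)$ is the total length of the sequences. It is \emph{$Q$-supported} if any two consecutive entries are at distance at most $3\ell$ or form an edge of $Q$.
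\end{definition}

Let $d'(u,v)=d(u,v)+\min(d(u,v),\ell)/W$. This is a metric, being an increasing concave function of $d$ that vanishes at $0$.

\begin{definition}
The \emph{reference tour} $T$ is an oriented tour of $X\cap V_j$ that is optimal for $d'$. An edge of $T$ is \emph{inner} if both its ends are in $Z$ and its length is at most $R$. If all edges qualify, we declare one of them not inner. The inner edges partition $X\cap Z$ into paths, possibly single points. These form the \emph{reference cover} $\mP_j$, and we put $c_j=c(\mP_j)$.
\end{definition}

\subsection{Algorithm Analysis}

The following lemma is where the containers enter. It is proved in Section~\ref{sec:zone}.

\begin{lemma}\label{lem:zone}
Fix the radii of stages $0,\dots,j$. There is a set $Q_j$ of $W^{O(1)}n/p$ edges such that, with probability at least $1-2n^{-5}$, the set $X$ has a $Q_j$-supported cover of cost at most $(1+1/W)c_j+5\tau/W$.
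\end{lemma}

We first check that cutting out the zones keeps the metric sparse.

\begin{claim}\label{clm:sparse}
For $0\le j\le J$ and $v\in V_j$, we have $\tau(V_j\cap B(v,5\ell_j))\le W^4\ell_j$.
\end{claim}
\begin{proof}
For $j=0$, the last point of $V_0\cap B(v,5\ell_0)$ in the order of $V$ has all the others as predecessors within distance $10\ell_0$. So this set has mass at most $L+1$, and \eqref{eq:small} applies.

Now take $v\in V_{j+1}$, and consider stage $j$. Every heavy point lies in $Z$. So if $v\notin Z$, then $v$ is not heavy and the bound holds. If $v\in P_h$, then $B(v,5W\ell)\subseteq B(h,10W\ell)$. The only points of $V_{j+1}$ in this ball are those of $P_h$, and \eqref{eq:small} applies again.
\end{proof}

\begin{claim}\label{clm:size}
A run adds $W^{O(1)}n/p$ edges.
\end{claim}
\begin{proof}
A net has at most $n(L/p+1)$ anchor edges. In step 1, each point of $V_0$ has at most $(L+1)/p$ neighbors in $V_0$, by the proof of Claim~\ref{clm:sparse}. Step 2(c) adds at most $2n(L/p+1)$ edges, because the teams are disjoint and $F$ is a forest. In step 3, Lemma~\ref{lem:net}(a) and Claim~\ref{clm:sparse} bound the mass of the net points within $5\ell_j$ of a given one by $10L(1+W^6)$. In step 4 the whole net has mass at most $10L(1+W^{25})$. A set of mass $x$ has at most $x/p$ points, and $J\le W$.
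\end{proof}

\begin{claim}\label{clm:short}
Suppose every point has an active anchor in each net of steps 3 and 4 in which it takes part. Let $u,v\in X\cap V_j$, where $d(u,v)\le3\ell_j$ or $j=J$. Then $H[X]$ has a $u$--$v$ path of length at most $(1+2/W)d(u,v)$.
\end{claim}
\begin{proof}
If $d(u,v)\le3\ell_0$, then $uv$ is an edge. If $3\ell_{i-1}<d(u,v)\le3\ell_i$ with $i\le j$, go through active anchors of $u$ and $v$ in $S(V_i,\ell_{i-1}/W)$. These are equal or adjacent by step 3, and the detour is at most $4\ell_{i-1}/W$. If $d(u,v)>3\ell_J$, use step 4 in the same way.
\end{proof}

Write $t=\tsp(X)$ and $t_j=\tsp(X\cap V_j)\le t$. Let $t^H_j$ be the length of a shortest closed walk in $H[X]$ that visits $X\cap V_j$. Call a stage \emph{regular} for $X$ if, for every hub $h$, the team $P_h$ has between $1$ and $4L$ active points and $\tsp(X\cap B_h)\ge\tau(B_h)$. Regularity does not depend on the radius drawn in that stage, and it fails with probability at most $2n^{-4}$.

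In a regular stage, choose an active \emph{station} $s_h\in P_h$ for each hub and view $F$ as a forest on the stations. Its edges then have length at most $4R$. Each $v\in Z$ is within $2\rho$ of its station $s_{h(v)}$, and $h(s_h)=h$. Two points of $Z$ at distance at most $2R$ have hubs at distance at most $3R$. Therefore \emph{the stations of all entries of a sequence in a cover lie in one tree of $F$}.

\begin{claim}\label{clm:hubs}
In a regular stage, $|\mH|R\le t/W$.
\end{claim}
\begin{proof}
The sets $B_h$ have diameter at most $10W\ell$ and are more than $10W\ell$ apart. Shortcut an optimal tour of $X$ to $\bigcup_h(X\cap B_h)$. Redirect each edge that leaves a set $B_h$ to the next point of that same set along the tour. No edge gets longer, and we obtain one tour for each $X\cap B_h$. Hence $|\mH|W^5\ell\le\sum_h\tsp(X\cap B_h)\le t$.
\end{proof}

Let $k(x)$ count the edges of $T$ with exactly one end at distance at most $x$ from $\mH$. Put $\xi_j=\rho\,k(\rho)$. The next two claims take the tour apart at a zone and put it back together.

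\begin{claim}\label{clm:split}
If $t\ge\tau$ and stage $j$ is regular, then $t_{j+1}+c_j\le t_j+8\xi_j+O(t/W)$.
\end{claim}
\begin{proof}
Take the edges of $T$ that are not inner. Join both ends of each path of $\mP_j$ to their stations, and add $F$. Only stations can have odd degree. Each tree of $F$ has an even number of odd stations, because the two ends of a path are joined to the same tree. So we may add a parity correction.

The result is connected. Indeed, follow $T$ and bypass each path through its tree. This walk passes through all of $(X\cap V_j)\setminus Z$, and it meets every tree because every station lies on some path. Finally, visit the other active points of each $P_h$ from $s_h$, at cost at most $4L\cdot20W\ell\le R$ per hub. Thus
$$t_{j+1}\le d(T)-d(\mP_j)+4\rho|\mP_j|+9R|\mH| .$$
The edge of $T$ that enters a path of $\mP_j$ comes from outside $Z$, or is longer than $R$, or is the exceptional edge. So $\rho|\mP_j|\le\xi_j+\rho\,d(T)/R+\rho$. Now use $d(T)\le(1+1/W)t_j$, $\rho\le R/W$, $\rho\le\tau/W$, and Claim~\ref{clm:hubs}.
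\end{proof}

\begin{claim}\label{clm:merge}
Suppose stage $j$ is regular and the hypothesis of Claim~\ref{clm:short} holds. If $\mP$ is a $Q_j$-supported cover of $X$, then $t^H_j\le t^H_{j+1}+(1+2/W)c(\mP)+4t/W$.
\end{claim}
\begin{proof}
Start from a closed walk attaining $t^H_{j+1}$. It visits all stations. By Claim~\ref{clm:short}, each sequence of $\mP$ gives a walk in $H[X]$ that is longer by a factor of at most $1+2/W$. Extend both ends of this walk to their stations, which lie in one tree of $F$. Then add a parity correction from $F$, of length at most $4R|\mH|$. These last edges are in $H$ by step 2(c). The union is connected, has even degrees, and contains $X\cap V_j$.
\end{proof}

It remains to bound the terms $\xi_j$. Let $I_j$ indicate that stages $0,\dots,j$ are all regular, and put $\Xi=\sum_jI_j\xi_j$.

\begin{claim}\label{clm:cut}
For every fixed $X$ with $t\ge\tau$, the expectation of $\Xi$ over the radii is at most $6\eta t$.
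\end{claim}
\begin{proof}
Fix the radii before stage $j$. This fixes $I_j$, $\mH$ and $T$. Let $\vol(x)=\int_0^xk(y)\,dy$. An edge $uv$ of $T$ contributes at most $\min(d(u,v),x)$ to $\vol(x)$, so $\vol(x)\le d(T)\le2t$. Only edges with an end in $Z$ contribute to $\vol(\rho)$, and at most $2|\mP_j|$ of these are not inner. Hence $\vol(\rho)\le c_j$.

Put $\rho_0=20W\ell$. The density of $\rho$ is $\kappa(x/\rho_0)^{-\eta}/x$, where $\kappa=\eta/(1-W^{-\eta})\le2\eta$. Integrating by parts and using $W^{-\eta}=1/\ln n$,
$$\E[\xi_j]=\kappa\int_{\rho_0}^{W\rho_0}(x/\rho_0)^{-\eta}k(x)\,dx\le\kappa W^{-\eta}\vol(W\rho_0)+\eta\,\E[\vol(\rho)]\le\frac{4\eta t}{\ln n}+\eta\,\E[c_j].$$
Multiply by $I_j$ and sum over the at most $\ln n$ stages. This gives $\E[\Xi]\le4\eta t+\eta\,\E[\sum_jI_jc_j]$. Summing Claim~\ref{clm:split} over the initial regular stages gives $\sum_jI_jc_j\le1.1\,t+8\,\Xi$. So $(1-8\eta)\E[\Xi]\le5.1\,\eta t$.
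\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The size bound is Claim~\ref{clm:size}. Call a run \emph{successful} for $X$ if $t\ge\tau$, every point has an active anchor in each net of steps 1, 3 and 4 in which it takes part, and every stage is regular and satisfies the conclusion of Lemma~\ref{lem:zone}. For any fixed radii, a union bound shows that a run is successful with probability at least $1-n^{-3}$.

Consider a successful run. The anchor edges of step 1 give $\tsp_H(X)\le t^H_0+2\tau/W$, and Claim~\ref{clm:short} gives $t^H_J\le(1+2/W)t_J$. Apply Claim~\ref{clm:merge} with Lemma~\ref{lem:zone} in every stage, and then Claim~\ref{clm:split}:
\begin{align*}
\tsp_H(X)&\le(1+4/W)\Big(t_J+\sum_jc_j\Big)+O(t\ln n/W)\\
&\le(1+4/W)(t+8\,\Xi)+O(t\ln n/W).
\end{align*}
If $\Xi\le12\eta t$, this is at most $(1+\epsilon)t$.

For every $X$ with $t\ge\tau$, Claim~\ref{clm:cut} and Markov's inequality show that a run has $\Xi\le12\eta t$ with probability at least $1/2$. So at least one of the $\lceil3\log_2n\rceil$ runs has this property, except with probability $n^{-3}$. The total failure probability, over $X$ and the radii, is $O(n^{-3}\log n)\le1/n$. By averaging, some fixed choice of the radii achieves this bound.
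\end{proof}

\section{Proof of Lemma~\ref{lem:zone}}\label{sec:zone}

Fix a stage with $Z\ne\emptyset$, and recall that $\tau/\ell\ge W^{24}$ and $\rho\le20W^2\ell$. Order $Z$ as in Definition~\ref{def:net}. Put
$$r=\ell/(10W),\qquad S=S(Z,r),\qquad N=W^2\tau/\ell .$$
We call the points of $S$ \emph{landmarks}. By Lemma~\ref{lem:net}(a), $2\pi(S)+L\le N$. Call $X$ \emph{typical} if:
\begin{enumerate}
\item[(i)] every $v\in X\cap Z$ has an active anchor $a(v)\in S$;
\item[(ii)] $|X\cap S|\le N$;
\item[(iii)] $\mst(X\cap V_j\cap B(a,5\ell))\le W^5\ell$ for every landmark $a$.
\end{enumerate}
By \eqref{eq:ch}, Claim~\ref{clm:sparse} and Lemma~\ref{lem:net}(c), $X$ is typical except with probability $n^{-16}$.

\subsection{The Structure of the Reference Tour}

Call an edge of the reference cover \emph{long} if its length exceeds $\ell$. Each long edge has a tail and a head, given by the orientation of $T$.

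\begin{claim}\label{clm:long}
If $X$ is typical, the tails of distinct long edges have distinct values of $a(\cdot)$, and so do their heads. In particular there are at most $N$ long edges.
\end{claim}
\begin{proof}
Suppose $(u,v)$ and $(u',v')$ are long and $a(u)=a(u')$. Then $d(u,u')\le2r$, and the four points are distinct. Replace the two edges by $uu'$ and $vv'$, which gives another tour. The old edges have $d'$-length $d(u,v)+d(u',v')+2\ell/W$. The new ones have $d'$-length at most $d(u,v)+d(u',v')+6r+\ell/W$, which is smaller. This contradicts the choice of $T$. The argument for heads is symmetric.
\end{proof}

\begin{claim}\label{clm:ball}
If $X$ is typical and $a\in S$, the edges of $T$ with both ends in $B(a,5\ell)$ have total length at most $4W^5\ell$.
\end{claim}
\begin{proof}
Delete these edges. Add a minimum spanning tree of $X\cap V_j\cap B(a,5\ell)$ and a parity correction from that tree. The result is connected and has even degrees, so it can be shortcut to a tour in the metric $d'$. As $T$ is optimal for $d'$, the deleted edges are no longer in $d'$ than the added ones. Now use $d\le d'\le2d$ and (iii).
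\end{proof}

\subsection{Choosing the Container}

Let $c^*$ be the least $x$ with $\Pr[c_j\le x]\ge n^{-5}$. Let $\mA$ be the family of typical sets with $c_j\le c^*$. Then $\Pr[X\in\mA]\ge n^{-5}/2$.

Put $\Lambda=\lceil W^6\rceil$. Let $G$ be the graph on the $m=2\Lambda|S|$ vertices $S\times\{1,\dots,\Lambda\}\times\{+,-\}$ that has an edge of cost $d(a,b)$ between $(a,i,+)$ and $(b,i,-)$ whenever $0<d(a,b)\le2R$.

Take $X'\in\mA$ and its reference cover. Delete every $\Lambda$-th long edge along each path. This raises the cost by at most $4\rho N/\Lambda\le\tau/W$. Number the remaining long edges $1,2,\dots$ along each of the resulting paths. Represent a long edge $(u,v)$ with number $i$ by the edge of $G$ between $(a(u),i,+)$ and $(a(v),i,-)$. By Claim~\ref{clm:long}, these edges form a matching $M(X')$.

Apply Lemma~\ref{lem:cont} to $G$ with $s=\min\{m/2,\lfloor W^{-24}\tau/\ell\rfloor\}\ge1$. There are at most $m^{2s}\le\exp(W^{-23}\tau/\ell)$ containers. So there is one container and a family $\mA'\subseteq\mA$ with
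\begin{equation}\label{eq:served}
\Pr[X\in\mA']\ge\tfrac12n^{-5}\exp(-W^{-23}\tau/\ell)
\end{equation}
such that, for each $X'\in\mA'$, the container holds a minimum-cost perfect matching of the vertices of $M(X')$.

Let $Q_j$ be the set of pairs $ab$ underlying the edges of this container. Either $s=m/2$, or $s\ge W^{-26}N/2\ge W^{-26}p|S|/2$. In both cases $|Q_j|\le3m^2/s\le W^{O(1)}n/p$, as required.

\begin{claim}\label{clm:way}
Every $X'\in\mA'$ has a cover of cost at most $(1+1/W)c^*+\tau/W$ in which some entries, all of them landmarks, are designated as \emph{waypoints}, so that:
\begin{enumerate}
\item each landmark occurs as a waypoint at most $W^6$ times;
\item each piece of a sequence that has no waypoint in its interior is a single edge of $Q_j$ or has length at most $3\ell$.
\end{enumerate}
\end{claim}
\begin{proof}
Removing the numbered long edges breaks the paths into \emph{segments}, all of whose edges have length at most $\ell$. The \emph{index} of a segment is the number of long edges before it on its path. Each vertex $(a,i,+)$ of $M(X')$ corresponds to the last point of one segment of index $i-1$. Each vertex $(b,i,-)$ of $M(X')$ corresponds to the first point of one segment of index $i$.

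Let $M'$ be the container's perfect matching of these vertices. For each edge of $M'$, say between $(a,i,+)$ and $(b,i,-)$, link the two corresponding segments through $a$ and $b$, and make these two entries waypoints. Indices increase along links, so no cycle forms and the number of sequences is unchanged. Since $M'$ costs no more than $M(X')$, the length grows by at most $4r$ per long edge. There are at most $c^*/\ell$ long edges.

Next, scan each segment and mark a point $u$ whenever the distance traveled since the previous mark, or since the start of the segment, is at least $\ell$. Replace $u$ by $u,a(u),u$, and make $a(u)$ a waypoint. There are at most $c^*/\ell$ marks, and each costs at most $2r$. The total increase from links and marks is at most $6rc^*/\ell\le c^*/W$.

The distance traveled between marks is less than $2\ell$, which gives property 2. For property 1, a landmark $a$ is used by at most two links, by Claim~\ref{clm:long}. The marks $u$ with $a(u)=a$ end edge-disjoint pieces of $T$ of length at least $\ell$, all lying in $B(a,5\ell)$. By Claim~\ref{clm:ball} there are at most $4W^5$ of them.
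\end{proof}

\subsection{Repairing the Cover}

Put $\omega_v=\min(w_v,\ell)$ for $v\in Z$, and $\omega_v=0$ otherwise. Every landmark has $\omega_v\ge r$.

\begin{claim}\label{clm:repair}
Let $X'\in\mA'$, and let $X$ satisfy \eqref{eq:pred} for the order of $Z$. Then $X$ has a $Q_j$-supported cover of cost at most
$$(1+1/W)c^*+\tau/W+W^{10}\sum_{v\in X\triangle X'}\omega_v .$$
\end{claim}
\begin{proof}
Take the cover of Claim~\ref{clm:way}. Delete all entries that are not in $X$, cut the sequence at every deleted waypoint, and discard empty sequences. By the triangle inequality the length does not grow. Two entries that are now consecutive had no waypoint between them. So they are within distance $3\ell$ or form an edge of $Q_j$. A landmark $a\in X'\setminus X$ causes at most $W^6$ cuts, which cost at most $4\rho W^6\le W^{10}\omega_a$.

Now insert the points $v\in(X\setminus X')\cap Z$, following the order of $Z$. If $w_v\le\ell$, then $v$ has a predecessor $u\in X$ within distance $w_v$, and $u$ is already covered. Replace one occurrence of $u$ by $u,v,u$, at cost at most $2\omega_v$. If $w_v>\ell$, make $v$ a new sequence, at cost $4\rho\le W^{10}\omega_v$.
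\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:zone}]
By Lemma~\ref{lem:net}(b), $\sum_vp_v\omega_v\le L^2(\ell+\tau)\le W\tau$. Apply Lemma~\ref{lem:conc} to $\mA'$ with $\Omega=W\tau$, $b=\ell$ and $\delta=W^{-12}$. Together with \eqref{eq:served}, it gives
$$\Pr[f(X)\ge4W^{-11}\tau]\le2n^5\exp(-W^{-23}\tau/\ell)\le2n^5e^{-W}.$$
Moreover, \eqref{eq:pred} fails with probability at most $n^{-19}$, and $c_j<c^*$ with probability less than $n^{-5}$. The three probabilities sum to at most $2n^{-5}$. If none of these events occurs, Claim~\ref{clm:repair} applied to the nearest $X'\in\mA'$ gives a $Q_j$-supported cover of cost at most $(1+1/W)c_j+5\tau/W$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACR26} S. Ahmadian, E. Cohen and M. Roghani. Locally sparsified, globally near-optimal: matching under independent vertex arrivals. arXiv:2609.27161, 2026.
\bibitem{AMS12} N. Alon, A. Moitra and B. Sudakov. Nearly complete graphs decomposable into large induced matchings and their applications. STOC 2012.
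\bibitem{ABGR25} A. Azarmehr, S. Behnezhad, A. Ghafari and R. Rubinfeld. Stochastic matching via in-n-out local computation algorithms. STOC 2025.
\bibitem{Bar96} Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
\bibitem{BGK16} Y. Bartal, L.-A. Gottlieb and R. Krauthgamer. The traveling salesman problem: low-dimensionality implies a polynomial time approximation scheme. \emph{SIAM J. Comput.}, 2016.
\bibitem{Beh26} S. Behnezhad. Stochastic matching with polynomial degree. arXiv:2611.03367, 2026.
\bibitem{BDH20} S. Behnezhad, M. Derakhshan and M. Hajiaghayi. Stochastic matching with few queries: $(1-\epsilon)$ approximation. STOC 2020.
\bibitem{Blum15} A. Blum, J. Dickerson, N. Haghtalab, A. Procaccia, T. Sandholm and A. Sharma. Ignorance is almost bliss: near-optimal stochastic matching with few queries. EC 2015.
\bibitem{vdB26} J. van den Brand, I. L. G{\o}rtz, C. Pabbaraju, D. Panigrahi, C. Stein, M. Stouras, O. Svensson and A. Vakilian. An optimal algorithm for stochastic vertex cover. STOC 2026.
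\bibitem{DGY26} M. Derakhshan, A. Ghasemi and T. Yu. Settling the query complexity of weighted stochastic matching. arXiv:2612.26918, 2026.
\bibitem{GVY96} N. Garg, V. Vazirani and M. Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. \emph{SIAM J. Comput.}, 1996.
\bibitem{GV06} M. Goemans and J. Vondr\'ak. Covering minimum spanning trees of random subgraphs. SODA 2004; \emph{Random Structures \& Algorithms}, 2006.
\bibitem{Gon85} T. Gonzalez. Clustering to minimize the maximum intercluster distance. \emph{Theoret. Comput. Sci.}, 1985.
\bibitem{Jai88} P. Jaillet. A priori solution of a traveling salesman problem in which a random subset of the customers are visited. \emph{Operations Research}, 1988.
\bibitem{KW82} D. Kleitman and K. Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.}, 1982.
\bibitem{Sub26} A randomized subexponential algorithm for TSP with arbitrary real weights. arXiv:2612.29550, 2026.
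\bibitem{Von07} J. Vondr\'ak. Shortest-path metric approximation for random subgraphs. \emph{Random Structures \& Algorithms}, 2007.
\end{thebibliography}

\appendix
\section{Lower Bounds}\label{app}

\smparagraph{$\Omega(n/p)$ edges are needed.} Let all $p_v$ equal $p\in[20/n,1/2]$, and suppose $v$ has degree at most $1/(4p)$ in $H$. With probability at least $p\cdot\frac34\cdot\frac12>1/n$, the point $v$ is active, none of its neighbors is, and some other point is. Then $\tsp_H(X)=\infty$. So any graph as in Theorem~\ref{thm:main} has minimum degree above $1/(4p)$.

\smparagraph{Independence is needed.} Alon, Moitra and Sudakov \cite{AMS12} construct graphs with $(1-o(1))\binom n2$ edges that are partitioned into induced matchings of size $r=n^{1-o(1)}$. Give these edges length $1$ and all other pairs length $2$. Let $X$ be the vertex set of a uniformly random one of the matchings, so that $\tsp(X)=3r$. If $H$ has $o(n^2)$ edges, then with probability $1-o(1)$ it contains only $o(r)$ edges of that matching. In that case $(2-o(1))r$ points can be entered only along edges of length $2$. The ratio is at least $4/3-o(1)$.

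\smparagraph{The triangle inequality is needed.} Take a center and $k$ clients, all of them always active and pairwise joined by edges of length $1$. Give each client $h=\lfloor\log_2(k/\ln^2k)\rfloor$ private relays. A relay is active with probability $1/2$ and is joined to its client and to the center by edges of length $0$. This graph has $n=\Theta(k\log k)$ vertices.

Call a client \emph{stranded} if it has no active relay. With probability $1-o(1)$, the number $\sigma$ of stranded clients is $\Theta(\log^2k)$. The active subgraph has a spanning closed walk of length at most $\sigma+1$. Suppose $H$ has at most $k^2/\ln^3k$ edges. The expected number of its edges between two stranded clients is $O(\log k)$. So with probability $1-o(1)$, all but $o(\sigma)$ stranded clients have no stranded neighbor in $H$. A closed walk in $H[X]$ enters and leaves each of these along unit edges, and no such edge serves two of them. Its length is therefore at least $(2-o(1))\sigma$. Hence any fixed ratio below $2$ requires $\Omega(n^2/\log^5n)$ edges.

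\end{document}
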